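\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\def\bA{{\mathbb A}}
\def\bP{{\mathbb P}}
\def\cO{{\mathcal O}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cU{{\mathcal U}}
\def\sN{{\mathsf N}}
\def\bh{{\mathbf h}}
\def\fS{{\mathfrak S}}
\def\ord{\operatorname{ord}}
\def\vol{\operatorname{vol}}
\def\diag{\operatorname{diag}}
\def\Pic{\mathrm{Pic}}
\def\SL{\mathrm{SL}}
\def\GL{\mathrm{GL}}
\def\Bad{\mathrm{Bad}}

\title[Curves on del Pezzo surfaces]{Curves on split del Pezzo surfaces\\ via conic bundles and horocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using joint equidistribution of horocycles, we prove Peyre's all height form of Manin's conjecture for split quartic and quintic del Pezzo surfaces over every global function field, uniformly on the nef cone. We also prove Manin's conjecture for these surfaces with a power saving. For split cubic surfaces we obtain at least $15/16$ of the predicted number of points. There is no hypothesis on the size or the characteristic of the constant field.
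\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Manin's conjecture predicts the number of rational points of bounded height on a Fano variety (\cite{FMT, Peyre}). Over the function field of a curve, a rational point is a section of a fibration, so it has a numerical class. The all height form of the conjecture asks for the number of sections in each class (\cite{Peyre21}).

Tanimoto \cite{Tan25} proved this for rational curves on a split quintic del Pezzo surface over $\mathbb F_q$, along any ample ray, provided that $q$ is large in terms of the ray. Bernert, Faisant and Glas \cite{BFG26} removed the condition on $q$. For quartic surfaces, the method of \cite{DLTT25} needs $q$ to be large, and it misses some ample rays for every $q$, including the anticanonical one. In this paper we settle the split quartic case.

\subsection{Main results}

Let $B$ be a smooth geometrically integral projective curve of genus $g$ over $\mathbb F_q$, and put $K=\mathbb F_q(B)$. Let $S$ be a smooth del Pezzo surface of degree $9-n$ over $K$, where $4\le n\le 8$. We assume that $S$ is split, i.e., $\Pic(S)=\Pic(S_{\overline K})$. It need not be defined over $\mathbb F_q$.

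Fix a flat projective model $\mathcal X\to B$ and a homomorphism $\Pic(S)\to\Pic(\mathcal X)$ splitting the restriction map. Taking degrees along the section defined by $P\in S(K)$ gives a class $\bh(P)\in N_1(S)_{\mathbb Z}$. Let $S^\circ$ be the complement of the lines, i.e., of the $(-1)$-curves. We set
\begin{gather*}
h(\alpha)=-K_S.\alpha,\qquad \ell(\alpha)=\min_{L\text{ a line}}L.\alpha,\\
\sN(\alpha)=\#\{P\in S^\circ(K)\mid \bh(P)=\alpha\},\qquad \sN_d=\sum_{h(\alpha)=d}\sN(\alpha).
\end{gather*}
Let $\tau$ be the Tamagawa number, recalled in \eqref{eq:tau}. Peyre's constant $\alpha(S)$ is normalized so that there are $\alpha(S)d^n+O(d^{n-1})$ nef integral classes with $h=d$. Manin's conjecture predicts $\sN_d\sim\alpha(S)\tau q^dd^n$, possibly after removing a larger exceptional set.

\subsubsection*{Quintic and quartic del Pezzo surfaces}

\begin{theo}\label{theo:I}
There is an absolute constant $\delta>0$ with the following property. If $S$ has degree $4$ or $5$, then for all nef integral classes $\alpha$,
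\[
\sN(\alpha)=q^{h(\alpha)}\bigl(\tau+O(q^{-\delta\ell(\alpha)})\bigr).
\]
The implied constant is independent of $\alpha$.
\end{theo}

In particular, let $S_0$ be a split del Pezzo surface of degree $4$ or $5$ over any finite field $\mathbb F_q$. Taking $\mathcal X=S_0\times B$, we find that every ample class $\alpha$ satisfies
\[
\lim_{m\to\infty}\frac{\#\mathrm{Mor}(B,S_0,m\alpha)(\mathbb F_q)}{q^{mh(\alpha)}}=\tau .
\]

We also control the classes near the boundary of the nef cone. This gives Manin's conjecture with lower order terms.

\begin{theo}\label{theo:II}
If $S$ has degree $4$ or $5$, there is a quasi-polynomial $\mathsf P(d)=\alpha(S)\tau d^n+O(d^{n-1})$, of period dividing $60$, such that
\[
\sN_d=q^d\,\mathsf P(d)+O(q^{(1-\delta)d}),
\]
where $\delta>0$ is absolute.
\end{theo}

\subsubsection*{Low degree del Pezzo surfaces}

Let $S\to\bP^1\times\bP^1$ be a birational morphism, with conic classes $F,F'$. As in \cite{Tan25}, put
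\[
\mathfrak I(\alpha)=\min\{h(\alpha)-2F.\alpha,\ h(\alpha)-2F'.\alpha\}.
\]

\begin{theo}\label{theo:III}
Suppose that $S$ has degree at most $3$. There is an absolute $\delta>0$ such that, for every $\epsilon>0$ and every nef integral class $\alpha$ with $\mathfrak I(\alpha)\ge0$,
\[
\sN(\alpha)=q^{h(\alpha)}\bigl(\tau+O_\epsilon(q^{-\delta\min\{\mathfrak I(\alpha),\ell(\alpha)\}+\epsilon h(\alpha)})\bigr).
\]
Moreover,
\[
\liminf_{d\to\infty}\frac{\sN_d}{\alpha(S)\tau q^dd^n}\ \ge\ \frac{15}{16},\quad\frac{9}{16},\quad\frac{2367}{17920}
\]
in degrees $3$, $2$, $1$ respectively.
\end{theo}

\begin{rema}
We do not prove an asymptotic formula for $\sN_d$ in degree at most $3$. Remark~\ref{rema:cubic} explains where the argument stops.
\end{rema}

\subsection{History}

Split del Pezzo surfaces of degree at least $6$ are toric, and they were treated by Bourqui \cite{Bou03}. Das, Lehmann, Tanimoto and Tosteson \cite{DLTT25} counted rational curves on split quartic surfaces over $\mathbb F_q$, in a subcone of the nef cone depending on $\epsilon$, when $q^\epsilon>2^{32}$. Feng and Hase-Liu extended this to higher genus; see the introduction of \cite{Tan26a}, which treats certain non-split quartic surfaces for large $q$. The paper \cite{Tan25} gives the analogous result in degree $5$, and lower bounds in degree at most $3$, also for large $q$. Upper bounds are proved in \cite{GH24, Glas25, Tan26b}.

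For the constant model of the quintic surface, Theorem~\ref{theo:I} is due to \cite{BFG26}, which leaves the sum over the nef cone for future work. The new case of Theorem~\ref{theo:I} is therefore degree $4$.

We write $S$ as the quotient of an open subset of $(\bP^1)^n$ by $\mathbb G_a^{n-3}\rtimes\mathbb G_m$. This is the construction of Nagata and Mukai \cite{Nagata, Mukai}. It turns the count into an average of $n$ functions on horocycles, evaluated at $n$ linear forms in $n-3$ variables. For five forms in two variables we estimate the average by the induction in Furstenberg's theorem on weakly mixing systems \cite{Fur77}. The induction is made effective by a spectral gap, in the spirit of \cite{Ven10}, and it starts from Margulis's thickening argument. A related problem on pairs of horocycles is studied in \cite{BM23}.

The subdivision of the nef cone and the treatment of unbalanced vector bundles follow ideas of \cite{DLTT25, BFG26}. The virtual height zeta function comes from \cite{DLTT25}. Upper bounds through conic bundles are classical (\cite{HB97, GH24}).

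\section{Del Pezzo surfaces}

\subsection{Notation}

For a closed point $b\in B$ of degree $|b|$, put $q_b=q^{|b|}$. We write $K_b$, $\cO_b$, $\varpi_b$ and $\ord_b$ for the completion, its valuation ring, a uniformizer and the valuation. The valuation of a vector is the least valuation of its entries. For an adele $y\in\bA$ and an idele $t$ we put
\[
\kappa_b(y)=\max\{0,-\ord_b y\},\qquad \kappa(y)=\sum_b|b|\kappa_b(y),\qquad \deg t=\sum_b|b|\ord_bt .
\]
The Haar measures give $\cO_b$ and $\cO_b^\times$ volume $1$. Then $\bA/K$ has volume $q^{g-1}$. The idele classes of a given degree have volume $\varrho q^{g-1}$, where
\[
\varrho=\frac{q^{1-g}\,\#\Pic^0(B)}{q-1}=\lim_{T\to1}(1-T)Z_B(T/q)
\]
and $Z_B$ is the zeta function of $B$. For a $K$-vector space $V$, the group $[V]=(V\otimes\bA)/V$ is given its Haar probability measure.

Implied constants may depend on $q$, on the fixed geometric data and on $\epsilon$. The number $\epsilon>0$ is arbitrarily small and may change by a bounded factor from line to line. We use three standard facts:
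\begin{itemize}
\item $B$ has closed points of every large degree;
\item there are $O(q^d)$ effective divisors of degree $d$;
\item for an effective divisor $W$ and a constant $C$, both $C^{\#\mathrm{Supp}\,W}$ and the number of effective divisors below $W$ are $O(q^{\epsilon\deg W})$.
\end{itemize}

\subsection{Markings and heights}

A \emph{marking} presents $S$ as the blow-up of $\bP^2_K$ at ordered points $p_j=[v_j]$, $1\le j\le n$. Any three $v_j$ are independent, and we take $v_1,v_2,v_3$ to be the standard basis of $K^3$. Let $H,E_1,\dots,E_n$ be the usual basis of $\Pic(S)$, and let $F_j=H-E_j$. For a class $\alpha$ we write $h=h(\alpha)$ and
\[
k_j=E_j.\alpha,\quad D=\sum_jk_j-H.\alpha,\quad x_j=2k_j-D,\quad \lambda=(H-E_1-E_2).\alpha .
\]
Then
\begin{equation}\label{eq:identities}
h=2\sum_jk_j-3D,\qquad x_j=h-2F_j.\alpha,\qquad \lambda=\sum_{j\ge3}k_j-D .
\end{equation}

Write $\alpha=\sum_{i=0}^nm_i\beta_i$ in the basis of nef classes
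\[
\beta_0=H,\quad \beta_1=F_1,\quad \beta_2=F_1+F_2,\quad \beta_i=3H-E_1-\dots-E_i\quad(3\le i\le n).
\]
Their heights are $3,2,4$ and $9-i$. The \emph{chamber} of the marking is the set where $m_0,\dots,m_{n-1}\ge0$. Equivalently, $k_1\ge\dots\ge k_n$ and $H.\alpha\ge k_1+k_2+k_3$. These are the chambers of the Weyl group, so every class lies in the chamber of some marking. On the chamber we have $\ell(\alpha)=m_n$, because $\beta_n=-K_S$.

Heights attached to effective divisors are bounded below off their supports. Hence there is an integer $C_0\ge0$ such that $\sN(\alpha)=0$ unless $\ell(\alpha)\ge-C_0$. We call a class \emph{admissible} if $\ell(\alpha)\ge -C_0$. Admissible classes, and the classes $\bh(P)$, have height bounded below and coordinates $O(1+|h|)$. An admissible class in the chamber has $D\le k_4+\dots+k_n$, and so
\begin{equation}\label{eq:chamber}
x_1\ge x_2\ge x_3\ge x_4\ge
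\begin{cases}-C_0&\text{if }n=4,\\ |x_5|&\text{if }n=5.\end{cases}
\end{equation}

Let $s\in K_b^3$ satisfy $s\wedge v_j\ne0$ for all $j$. The model assigns a valuation $a_b(s)$ to $s$, viewed in the fiber of $\cO(-H)$ at $[s]$. It also assigns a valuation $\nu_{j,b}(s)$ to the canonical section of $\cO(E_j)$ at $[s]$. For $s\in K^3$ and $P=[s]$ we have
\[
H.\bh(P)=-\sum_b|b|a_b(s),\qquad E_j.\bh(P)=\sum_b|b|\nu_{j,b}(s).
\]
Choose a finite set $\Sigma$ of closed points such that, for $b\notin\Sigma$, any three $v_j$ form a basis of $\cO_b^3$ and
\begin{equation}\label{eq:localheights}
a_b(s)=\ord_bs,\qquad \nu_{j,b}(s)=\ord_b(s\wedge v_j)-\ord_bs .
\end{equation}
For $b\in\Sigma$, these equalities hold up to locally constant functions on $S(K_b)$.

Since $K_S=-3H+\sum E_j$, the local Tamagawa measure $\tau_b$ is described by
\begin{equation}\label{eq:measure}
q_b^{3a_b(s)+\sum_j\nu_{j,b}(s)}\,ds=(1-q_b^{-1})\,d^\times t\,d\tau_b ,
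\end{equation}
where $d^\times t$ is the measure along the fibers of $s\mapsto[s]$. For $b\notin\Sigma$ its mass is $1+(n+1)q_b^{-1}+q_b^{-2}$. The Tamagawa number is
\begin{equation}\label{eq:tau}
\tau=q^{2-2g}\varrho^{\,n+1}\prod_b(1-q_b^{-1})^{n+1}\tau_b(S(K_b)).
\end{equation}

\subsection{Geometry of conic bundles}

Let $\cE$ be a rank $2$ bundle on $B$. Line subbundles $\cL\subset\cE$ are always saturated. The \emph{excess} of $\cL$ is $\deg\cE-2\deg\cL$; it is the self-intersection of the corresponding section of the ruled surface. Let $\iota(\cE)$ be the least $\iota\ge0$ such that every excess is at least $-\iota$.

Let $M$ be an effective divisor, $\omega$ a line subbundle of $\cE|_M$, and $x\equiv\deg\cE\bmod 2$. We denote by $R(\cE,x,\omega)$ the number of line subbundles of excess $x$ that restrict to $\omega$.

\begin{lemm}\label{lemm:ranktwo}
There is a constant $\mathfrak c>0$ such that the following hold uniformly in $\cE,x,M,\omega$.
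\begin{enumerate}
\item $R(\cE,x,\omega)\ll1+q^{x-\deg M}$.
\item If $x\ge0$, then
\[
q^{-x}R(\cE,x,\omega)=\frac{\mathfrak c}{\#\bP^1(\cO_M)}+O\bigl((1+x)q^{\deg M-(x-\iota(\cE))/2}\bigr).
\]
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Passing to the kernel of $\cE\to\cE|_M/\omega$ reduces us to $M=0$. There are $\#\Pic^0(B)$ possible isomorphism classes $\cL$. If one of them occurs, then $\cE\otimes\cL^{-1}$ is an extension of a line bundle of degree $x$ by $\cO$. So $h^0(\cE\otimes\cL^{-1})\le1+\max\{0,x+1\}$.

(2) Put $\iota=\iota(\cE)$. By (1) we may assume $x\ge\iota$. Fix $\cL$ such that $\cF=\cE\otimes\cL^{-1}$ has degree $x$. For a reduced divisor $Z$, let $\cF_Z\subset\cF$ be the sheaf of sections that vanish on $Z$ and lie in $\omega$ along $M$. Its colength is
\[
l(Z)=\deg M+2\deg Z-\deg\gcd(Z,M)\ge2\deg Z.
\]
The number of nowhere vanishing sections of $\cF$ lying in $\omega$ along $M$ is $\sum_Z\mu(Z)(q^{h^0(\cF_Z)}-1)$.

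Put $z=(x-\iota)/2-\deg M-2g$. Quotient line bundles of $\cF$ have degree at least $(x-\iota)/2$. So for $\deg Z\le z$, Serre duality gives $h^1(\cF(-M-Z))=0$. Hence $h^0(\cF_Z)=x+2-2g-l(Z)$.

For $\deg Z>z$, the bundle $\cF(-Z)$ has no nonzero section unless $\deg Z\le(x+\iota)/2$. Saturating a nonzero section shows that
\[
q^{h^0(\cF(-Z))}\ll q^{(x+\iota)/2-\deg Z}+q^{x-2\deg Z}.
\]
The sum is therefore
\[
q^{x+2-2g}\sum_Z\mu(Z)q^{-l(Z)}+O\bigl((1+x)q^{(x+\iota)/2}+q^{x-z}\bigr).
\]
The series equals $1/(Z_B(q^{-2})\#\bP^1(\cO_M))$. We sum over $\cL$ and divide by $q-1$.
\end{proof}

For a smooth conic $C\in|F_1|$ over $K$, let $\sN_C(\alpha)$ be the number of points of $C(K)\setminus E_1$ of class $\alpha$.

\begin{lemm}\label{lemm:upper}
We have $\sN_C(\alpha)\ll q^{\epsilon h}(1+q^{x_1})$, and $\sN_C(\alpha)\neq0$ for $O(q^{2F_1.\alpha})$ conics $C$. Consequently:
\begin{enumerate}
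\item for each $j$, there are $O(q^{(1+\epsilon)d})$ points $P$ on smooth members of $|F_j|$ with $h(\bh(P))\le d$ and $2F_j.\bh(P)\le d$;
\item if $n\le5$, then $\sN_d\ll q^{(1+\epsilon)d}$.
\end{enumerate}
\end{lemm}

\begin{proof}
The conic $C$ corresponds to a plane in $K^3$ containing $v_1$ and no other $v_j$. Let $\cE\subset\cO^3$ be the associated subbundle. If $\sN_C(\alpha)\ne0$, then $\deg\cE=-F_1.\alpha+O(1)$. Lemma~\ref{lemm:ranktwo}(1), applied to the quotient of $\cO^3$ by the subbundle through $v_1$, bounds the number of such conics.

A point counted by $\sN_C(\alpha)$ is a line subbundle $\cL\subset\cE$ of degree $-H.\alpha+O(1)$. Its excess is $H.\alpha+k_1+O(1)$. For $j\ge2$, let $W_j$ be the divisor along which $\cL$ agrees with $p_j$. Then $\deg W_j=k_j+O(1)$.

The divisor $W_j$ is below the divisor along which $p_j$ lies in $\cE$, and the latter has degree $O(1+|h|)$. So there are $O(q^{\epsilon h})$ choices of $(W_j)$. Each choice determines the restriction of $\cL$ to $\mathrm{lcm}_jW_j$. This divisor has degree $\sum_{j\ge2}k_j+O(1)$, since the $p_j$ are distinct. Lemma~\ref{lemm:ranktwo}(1) now bounds $\sN_C(\alpha)$.

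Summing over $C$ and over polynomially many $\alpha$ gives (1), by \eqref{eq:identities}; the omitted points on $E_j$ add one point per conic. By \eqref{eq:chamber}, we obtain (2) by applying (1) to all markings.
\end{proof}

\section{Horocycles}

\subsection{Functions on a horocycle}\label{subsec:f}

A matrix $\mathbf g\in\GL_2(\bA)$ defines a bundle $\cE(\mathbf g)$ with generic fiber $K^2$. A row vector $z$ is regular at $b$ when $z\mathbf g_b\in\cO_b^2$. This bundle is trivialized along every effective divisor. Put $\mathbf u(\xi)=\left(\begin{smallmatrix}1&0\\ \xi&1\end{smallmatrix}\right)$.

Fix an idele $t$ of degree $-D$, an integer $k\ge0$ and $\omega\in\bP^1(\cO_M)$. Set $x=2k-D$ and
\begin{gather*}
Y(k,\omega)=\{y\in\bA\mid\kappa(y)=k,\ (y:1)\equiv\omega\bmod M\},\\
f(\xi)=q^{-x}\,\#\{\gamma\in K\mid t(\gamma+\xi)\in Y(k,\omega)\}\qquad(\xi\in[K]).
\end{gather*}
The set $Y(k,\omega)$ is invariant under $\prod_b\varpi_b^{M_b}\cO_b$. We have
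\begin{equation}\label{eq:mean}
\int_{[K]} f=q^{1-g-2k}\vol Y(k,\omega)\ll1,
\end{equation}
and, for reduced $M$,
\begin{equation}\label{eq:volume}
\vol Y(k,\omega)\ll q^{2k-\deg M}.
\end{equation}
Indeed, let $M_\infty$ be the part of $M$ where $\omega=\infty$. There are $O(q^{k-\deg M_\infty})$ possible polar divisors, and each contributes at most $q^{k-\deg(M-M_\infty)}$. The case $M=0$ gives the bound in \eqref{eq:mean}.

Let $\cE_\xi=\cE(\mathbf u(\xi)\diag(t,1))$. Its subbundle through $(\gamma,1)$ has excess $2\kappa(t(\gamma+\xi))-D$. Its subbundle through $(1,0)$ has excess $D$. Hence $\iota(\cE_\xi)\le|D|$, and
\begin{equation}\label{eq:fR}
f(\xi)=q^{-x}\bigl(R(\cE_\xi,x,\omega)-\varepsilon_0\bigr),
\end{equation}
where $\varepsilon_0\in\{0,1\}$ is independent of $\xi$.

\begin{lemm}\label{lemm:f}
The function $f$ has the following properties.
\begin{enumerate}
\item $f\ll1+q^{-x}$.
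\item If $x\ge0$, then $\int|f-\int f|\ll q^{2\deg M-x/3}$.
\item There are $O(q^{D+\deg M})$ nontrivial characters $\chi$ of $[K]$ with $\widehat f(\chi)\ne0$. For these, $\widehat f(\chi)\ll q^{-k+\epsilon(|D|+\deg M)}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Part (1) follows from \eqref{eq:fR} and Lemma~\ref{lemm:ranktwo}(1).

(2) If $D\le-\deg M-2g$, then $t^{-1}\prod\varpi_b^{M_b}\cO_b$ surjects onto $[K]$ by Riemann--Roch, so $f$ is constant. If $-\deg M-2g<D<0$, we apply Lemma~\ref{lemm:ranktwo}(2) with $\iota\le|D|$.

Suppose that $D\ge0$. If $\iota(\cE_\xi)=i>0$, then some $\gamma$ satisfies $2\kappa(t(\gamma+\xi))-D=-i$. By \eqref{eq:mean}, such $\xi$ form a set of measure $O(q^{-i})$. Thus $\int q^{\iota(\cE_\xi)/2}d\xi\ll1$, and we integrate Lemma~\ref{lemm:ranktwo}(2).

(3) Define a divisor $A$ by requiring that $\chi(\cdot/t)$ be trivial on $\varpi_b^{-i}\cO_b$ exactly when $i\le A_b$. It has degree $D+2g-2$, and it determines $\chi$ up to $q-1$ choices. The invariance of $Y(k,\omega)$ gives $\widehat f(\chi)=0$ unless $A+M\ge0$. This proves the first claim.

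Assume $A+M\ge0$. The integral of $\chi(y/t)$ over the part of $Y(k,\omega)$ with polar divisor $W$ is a product of local integrals. For $b\notin M$ the local integral is a Ramanujan sum. For $b\in M$ its domain is invariant under $\varpi_b^{M_b-W_b}\cO_b$, so it vanishes unless $W_b\le A_b+M_b$. In both cases it has absolute value at most $q_b^{\min\{W_b,A_b+M_b\}}$. Therefore
\[
\widehat f(\chi)\ll q^{-2k}\sum_{\deg W=k}q^{\deg\gcd(W,A+M)}\ll q^{-k}\,\#\{W'\mid0\le W'\le A+M\}.\qedhere
\]
\end{proof}

\subsection{Joint equidistribution}

Give $X=\SL_2(K)\backslash\SL_2(\bA)$ its invariant probability measure. Let $\mathbf K(M)$ be the kernel of $\prod_b\SL_2(\cO_b)\to\SL_2(\cO_M)$. A function on $X$ has \emph{level $M$} if it is right $\mathbf K(M)$-invariant. Put $\mathbf a_b=\diag(\varpi_b^{-1},\varpi_b)\in\SL_2(K_b)$. We use the following form of the Ramanujan bound.

\begin{theo}[Drinfeld \cite{Dri88}]\label{theo:Drinfeld}
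Let $\Psi,\Psi'\in L^2(X)$ be real functions of level $M$. If $b\notin M$ and $\mathbf g\in\SL_2(\cO_b)\,\mathbf a_b\,\SL_2(\cO_b)$, then
\[
\Bigl|\int_X\Psi(z\mathbf g)\Psi'(z)\,dz-\int_X\Psi\int_X\Psi'\Bigr|\le3q_b^{-1}\|\Psi\|_2\|\Psi'\|_2 .
\]
\end{theo}

This expresses the temperedness at $b$ of the orthogonal complement of the constants. For cusp forms, which are restrictions of cusp forms on $\GL_2$, temperedness is proved in \cite{Dri88}. The rest of the complement is spanned by unitary Eisenstein series (\cite{MW95}). By \cite{CHH88}, the matrix coefficient is bounded by the Harish-Chandra function. Its value at $\mathbf a_b$ is $(3q_b-1)/(q_b(q_b+1))$.

\begin{prop}\label{prop:mixing}
Let $l_1,\dots,l_r$ be nonzero, pairwise non-proportional linear forms on $K^2$, and put $\eta_r=10^{-r}$. Let $b_0$ be a closed point, and let $\Psi_1,\dots,\Psi_r:X\to[-1,1]$ have level $M$, where $\deg M\le\eta_r|b_0|$. Then
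\[
\int_{[K^2]}\prod_{j=1}^r\Psi_j\bigl(\mathbf u(l_j(\xi))\mathbf a_{b_0}\bigr)\,d\xi=\prod_{j=1}^r\int_X\Psi_j+O(q_{b_0}^{-\eta_r}).
\]
The implied constant depends only on $B$ and the forms.
\end{prop}

\begin{proof}
Put $Q=q_{b_0}$ and $\mathbf a=\mathbf a_{b_0}$. We may assume that $|b_0|$ is large. Note that $b_0\notin M$.

First let $r=1$. Let $\Theta$ be the density on $X$ of $\mathbf u(\xi)\mathbf k$, for uniformly distributed $\xi\in[K]$ and $\mathbf k\in\mathbf K(M)$. It has level $M$. It is supported on a finite union of $\mathbf K(0)$-orbits that is independent of $M$. Every $\mathbf K(M)$-orbit in this union has measure $\gg q^{-3\deg M}$. So $\|\Theta\|_2^2\le\|\Theta\|_\infty\ll q^{3\deg M}$, and Theorem~\ref{theo:Drinfeld} gives
\[
\iint\Psi_1(\mathbf u(\xi)\mathbf k\mathbf a)\,d\xi\,d\mathbf k=\int_X\Psi_1+O(q^{3\deg M/2}Q^{-1}).
\]
Outside a set of $\mathbf k$ of measure $1/(Q+1)$, we can write $\mathbf k_{b_0}=\mathbf u(\xi')\mathbf p$, with $\xi'\in\cO_{b_0}$ and $\mathbf p\in\SL_2(\cO_{b_0})$ upper triangular. Since $\mathbf a^{-1}\mathbf p\mathbf a\in\SL_2(\cO_{b_0})$, the integrand is then $\Psi_1(\mathbf u(\xi+\xi')\mathbf a)$. This proves the case $r=1$.

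Now let $r\ge2$. Choose $\zeta\in K^2$ spanning the kernel of $l_r$, and put $c_j=l_j(\zeta)\ne0$ for $j<r$. Choose a closed point $b_1$ of degree $\lceil2\eta_r|b_0|\rceil$. Then $b_1\notin M+b_0$, the $c_j$ are units at $b_1$, and $\deg(M+2b_1)\le\eta_{r-1}|b_0|$.

Write $z_j=\mathbf u(l_j(\xi))\mathbf a$, and let $\mathbb E_\rho$ denote the average over $\rho\in\varpi_{b_1}^{-1}\cO_{b_1}\subset\bA$. Put
\[
A(\xi)=\mathbb E_\rho\prod_{j<r}\Psi_j(z_j\mathbf u(c_j\rho)),\qquad \Pi=\prod_{j<r}\int_X\Psi_j .
\]
The matrices $\mathbf u(c_j\rho)$ commute with $\mathbf a$. So the substitution $\xi\mapsto\xi+\rho\zeta$ shows that our integral equals $\int\Psi_r(z_r)A(\xi)\,d\xi$. The same substitution and the induction hypothesis give $\int A=\Pi+O(Q^{-\eta_{r-1}})$.

The function $z\mapsto\Psi_j(z\mathbf u(c_j\rho))\Psi_j(z\mathbf u(c_j\rho'))$ has level $M+2b_1$. So the induction hypothesis also gives
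\[
\int A^2=\mathbb E_{\rho,\rho'}\prod_{j<r}\int_X\Psi_j\bigl(z\mathbf u(c_j(\rho-\rho'))\bigr)\Psi_j(z)\,dz+O(Q^{-\eta_{r-1}}).
\]
With probability $1-q_{b_1}^{-1}$ we have $\ord_{b_1}(\rho-\rho')=-1$. In that case $\mathbf u(c_j(\rho-\rho'))$ lies in the double coset of $\mathbf a_{b_1}$. Theorem~\ref{theo:Drinfeld} now yields $\int A^2=\Pi^2+O(Q^{-2\eta_r})$.

It follows that $\int(A-\Pi)^2\ll Q^{-2\eta_r}$. By Cauchy--Schwarz, our integral is $\Pi\int\Psi_r(z_r)\,d\xi+O(Q^{-\eta_r})$. We conclude by the case $r=1$.
\end{proof}

\section{Our set up}

\subsection{Nagata's torsor}

Fix a marking. Put $\sigma(y)=\sum_jy_jv_j$ and $G=\ker(\sigma:K^n\to K^3)$. Any $n-3$ of the $y_j$ are coordinates on $G$. Let $\cU\subset(\bP^1)^n$ be the open set defined by two conditions:
\begin{itemize}
\item at most one coordinate is infinite;
\item $\sum_{i\ne j}y_i\,v_i\wedge v_j\ne0$ for each $j$ such that all $y_i$ with $i\ne j$ are finite.
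\end{itemize}
Its complement has codimension $2$. The group $G\rtimes\mathbb G_m$ acts on $\cU$ by $y\mapsto ty+\xi$.

The map $y\mapsto[\sigma(y)]$ extends to a Zariski locally trivial torsor $\pi:\cU\to S$ under this group. To see this, consider the locus where the $y_i$ with $i\ne j$ are finite, and use $G$ to make $n-3$ of them zero. What remains is the $\mathbb G_m$-torsor $\bP^1\times(\mathbb G_a^2\setminus0)\to\mathrm{Bl}_{p_j}\bP^2$, restricted to the complement of the other $p_i$. The same description holds over $\cO_b$ for $b\notin\Sigma$.

We choose locally constant, compactly supported functions $\Phi_b\ge0$ on $\cU(K_b)$ such that
\begin{equation}\label{eq:fiber}
\int_{K_b^\times}\int_{G\otimes K_b}\Phi_b(ty+\xi)\,d\xi_4\cdots d\xi_n\,d^\times t=1\qquad\text{for all }y\in\cU(K_b).
\end{equation}
For $b\notin\Sigma$ we take the indicator function of $\cU(\cO_b)$. For $b\in\Sigma$ we take the indicator function of a compact open set surjecting onto $S(K_b)$, and divide it by its fiber integral. We extend $\Phi_b$ by zero to $\bP^1(K_b)^n$.

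\subsection{Defects}

Let $y\in K_b^n$, and suppose that $s=\sigma(y)$ satisfies $s\wedge v_j\neq0$ for all $j$. We define a class $\theta_b(y)$ by
\[
k_j(\theta_b)=\kappa_b(y_j)-\nu_{j,b}(s),\qquad D(\theta_b)=-a_b(s)-\sum_j\nu_{j,b}(s).
\]
We call its height the \emph{defect}:
\begin{equation}\label{eq:defect}
e_b(y)=h(\theta_b)=2\sum_j\kappa_b(y_j)+3a_b(s)+\sum_j\nu_{j,b}(s).
\end{equation}
Near a point of $\cU(K_b)$ with $y_j=\infty$, the quantities $\ord_bs+\kappa_b(y_j)$ and $\ord_b(s\wedge v_j)$ are constant. So is $\ord_b(s\wedge v_i)+\kappa_b(y_j)$ for $i\ne j$. Hence $\theta_b$ extends to a locally constant function on $\cU(K_b)$. For $b\notin\Sigma$ it vanishes on $\cU(\cO_b)$.

\begin{lemm}\label{lemm:defect}
\begin{enumerate}
\item The numbers $e_b(y)$ and $F_j.\theta_b(y)$ are nonnegative for $b\notin\Sigma$, and bounded below for $b\in\Sigma$. For $b\notin\Sigma$ we have $e_b(y)=0$ exactly when $y\in\cU(\cO_b)$.
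\item Fix $b\notin\Sigma$ and $s_0\in K_b^3$ with all $s_0\wedge v_j\ne0$. Let $V_b(i)$ be the measure, for $d^\times t\,dy_4\cdots dy_n$, of the set of $(t,y)$ with $\sigma(y)=ts_0$ and $e_b(y)=i$. Then
\[
V_b(0)=1,\qquad V_b(1)\ll1,\qquad V_b(i)\ll i^{n+1}q_b^{i/2-1}\quad(i\ge2).
\]
Moreover $V_b(1)=0$ unless $[s_0]$ reduces modulo $b$ into a line through two of the $p_j$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $b\notin\Sigma$. We have $F_j.\theta_b=\sum_{i\ne j}\kappa_b(y_i)+\ord_b(s\wedge v_j)\ge0$.

Renumber the points so that the numbers $\kappa_j=\kappa_b(y_j)$ decrease. Put $a=\ord_bs$ and $a'=\max_j\ord_b(s\wedge v_j)$. At most one $\nu_{j,b}$ is nonzero, so $\sum_j\nu_{j,b}=a'-a$. Hence
\begin{equation}\label{eq:sum}
e_b=2(\kappa_1+a)+(\kappa_2+a')+\kappa_2+2\kappa_3+\dots+2\kappa_n .
\end{equation}
Every term is nonnegative, since $a\ge-\kappa_1$ and $a'\ge\ord_b(s\wedge v_1)\ge-\kappa_2$. If $e_b=0$, then $\kappa_2=a'=0$, and this implies $y\in\cU(\cO_b)$. For $b\in\Sigma$ these formulas and inequalities hold up to $O(1)$. This proves (1), and $V_b(0)=1$ by \eqref{eq:fiber}.

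The ordering and the $n+1$ terms of \eqref{eq:sum} determine $\ord_bt$ and all $\kappa_j$. So $e_b=i\ge1$ leaves $O(i^{n+1})$ possibilities. Each has measure at most $q_b^{\kappa_4+\dots+\kappa_n}$. The exponent is $0$ if $\kappa_3=0$, and it is at most $i/2-1$ otherwise.

Finally suppose that $e_b=1$. Then $\kappa_3=0$ and $a=-\kappa_1$. If $\kappa_1>0$, then $\ord_b\det(v_1,v_2,s)\ge0>a$, so $[s]$ reduces into the line $p_1p_2$. If $\kappa_1=0$, then $a'=1>a$, so $[s]$ reduces to some $p_j$.
\end{proof}

\subsection{The space of quasi-sections}

For a class $\alpha$, let $Y_\alpha=\{y\in\bA^n\mid\kappa(y_j)=k_j\text{ for all }j\}$. The space of \emph{quasi-sections} of class $\alpha$ is
\[
\{(t,s,y)\in\bA^\times\times K^3\times Y_\alpha\mid\deg t=-D,\ \sigma(y)=ts\}/K^\times .
\]
It carries the product of $d^\times t$, the counting measure, and $dy_4\cdots dy_n$. For a function $\Phi(y)$, let $I_\alpha(\Phi)$ be its integral over this space. For $A\subset S(K)\setminus\bigcup E_j$, let $I^A_\alpha(\Phi)$ be the part of the integral where $[s]\in A$. The expected value of $q^{-h}I_\alpha(\Phi)$ is
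\[
J_\alpha(\Phi)=\varrho\,q^{2-2g-2\sum_jk_j}\int_{Y_\alpha}\Phi\,dy .
\]

If a quasi-section of class $\alpha$ lies over $P=[s]\in S(K)\setminus\bigcup E_j$, then the definitions give
\begin{equation}\label{eq:class}
\alpha=\bh(P)+\sum_b|b|\,\theta_b(y).
\end{equation}

Let $\Bad(y)$ be the set of $b\notin\Sigma$ with $y_b\notin\cU(\cO_b)$. Put $w(y)=1$ if this set is empty, and $w(y)=0$ otherwise. For a class $\theta$, let $\Phi^\theta$ be the restriction of $\prod_{b\in\Sigma}\Phi_b$ to the set where $\sum_{b\in\Sigma}|b|\theta_b=\theta$. Only finitely many $\Phi^\theta$ are nonzero, and they depend only on the image of $y$ in $\bP^1(\cO_{M_\Sigma})^n$ for a fixed divisor $M_\Sigma$. By \eqref{eq:fiber} and \eqref{eq:class},
\begin{equation}\label{eq:param}
\#\{P\in A\mid\bh(P)=\alpha\}=\sum_\theta I^A_{\alpha+\theta}(\Phi^\theta w).
\end{equation}

\section{Main results}

Put $c(\alpha)=q^{-h(\alpha)}\sN(\alpha)$ and $\delta_1=10^{-8}$. We first treat classes satisfying one of the following conditions:
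\begin{itemize}
\item[(I)] $n\le5$, and $\alpha$ is admissible and lies in the chamber;
\item[(II)] $\alpha$ is nef, $k_1,k_2\ge2(|D|+\lambda)$, and $8F_1.\alpha\le h$.
\end{itemize}

\subsection{Counting quasi-sections}

\begin{prop}\label{prop:equi}
Let $\alpha$ lie within a fixed distance of a class satisfying \textup{(I)} or \textup{(II)}, and let $\lambda$ be large. If $\deg M\le\delta_1\lambda$ and $\Phi:\bP^1(\cO_M)^n\to[-1,1]$, then
\[
q^{-h}I_\alpha(\Phi)=J_\alpha(\Phi)+O(q^{2n\deg M-\delta_1\lambda+\epsilon h}).
\]
\end{prop}

\begin{proof}
We may assume that all $k_j\ge0$. Since $\#\bP^1(\cO_M)\le q^{2\deg M}$, it suffices to treat the indicator function of a point $(\omega_j)$, with error $O(q^{-\delta_1\lambda+\epsilon h})$.

Fix $t$, and let $f_j$ be the function attached to $(t,k_j,\omega_j)$ in Section~\ref{subsec:f}. We substitute $y=t(\gamma+\xi)$ with $\gamma\in K^n$ and $\xi\in[G]$. The integral over $s$ and $y$ becomes
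\[
q^{(n-3)(D+g-1)+\sum_jx_j}\int_{[G]}\prod_jf_j(\xi_j)\,d\xi .
\]
By \eqref{eq:identities}, the exponent is $h+(n-3)(g-1)$. In view of \eqref{eq:mean}, it is enough to prove, uniformly in $t$, that
\begin{equation}\label{eq:independence}
\int_{[G]}\prod_jf_j(\xi_j)\,d\xi=\prod_j\int f_j+O(q^{-\delta_1\lambda+\epsilon h}).
\end{equation}

\emph{Case \textup{(I)} with $x_3\ge10^{-7}\lambda$.} This includes $n=4$, where $2\lambda=x_3+x_4$. By \eqref{eq:chamber} and Lemma~\ref{lemm:f}(1), the functions $f_1,\dots,f_4$ are bounded. Each $\xi_j$ is uniformly distributed, and for $n=5$ the $\xi_j$ are pairwise independent. So for $j\le3$, replacing $f_j$ by its mean costs $O(\int|f_j-\int f_j|)$. By Lemma~\ref{lemm:f}(2), this is
\[
\ll q^{2\deg M-x_3/3}\le q^{-\delta_1\lambda}.
\]
At most two functions remain, and their integral factors.

\emph{Case \textup{(I)} with $x_3<10^{-7}\lambda$.} Here $n=5$ and $D=2\lambda-x_3-x_4-x_5\ge\lambda+2$. Choose $b_0$ of degree $\lfloor D/2\rfloor$. Multiplying $t$ by an element of $K^\times$ changes neither side of \eqref{eq:independence}. So we may assume that $t=t_0\varpi_{b_0}^{-2}$, with the divisor of $t_0$ in a fixed finite set. Then
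\[
\diag(t,1)=\mathbf a_{b_0}\varpi_{b_0}^{-1}\diag(t_0,1).
\]
By \eqref{eq:fR} we have $f_j(\xi)=\Psi_j(\mathbf u(\xi)\mathbf a_{b_0})$, where
\[
\Psi_j(z)=q^{-x_j}\bigl(R(\cE(z\varpi_{b_0}^{-1}\diag(t_0,1)),x_j,\omega_j)-\varepsilon_{0,j}\bigr).
\]
These functions on $X$ have a common level of degree $\deg M+O(1)$. Lemma~\ref{lemm:ranktwo}(1) and \eqref{eq:chamber} give $\prod_j\|\Psi_j\|_\infty\ll q^{x_3}$. The five coordinates are pairwise non-proportional forms on $G\cong K^2$. Proposition~\ref{prop:mixing}, with $r=5$ and with $r=1$, gives \eqref{eq:independence} with error
\[
\ll q^{x_3-10^{-5}\lambda/2}\le q^{-\delta_1\lambda}.
\]

\emph{Case \textup{(II)}.} For $j=1,2$ we have $x_j\ge3|D|+4\lambda-O(1)$. Lemma~\ref{lemm:ranktwo}(2), with $\iota\le|D|$, gives $f_j=\int f_j+O(q^{\deg M-\lambda})$ pointwise.

The coordinates $\xi_3,\dots,\xi_n$ identify $G$ with the hyperplane $\sum_{j\ge3}c_j\xi_j=0$, where $c_j=\det(v_1,v_2,v_j)\ne0$. Hence
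\[
\int_{[G]}\prod_{j\ge3}f_j(\xi_j)\,d\xi=\sum_\chi\prod_{j\ge3}\widehat f_j(\chi(c_j\,\cdot)).
\]
By Lemma~\ref{lemm:f}(3) and \eqref{eq:identities}, the nontrivial $\chi$ contribute $O(q^{\deg M-\lambda+\epsilon h})$. This proves \eqref{eq:independence}.
\end{proof}

\subsection{Virtual curve counting}

Formula \eqref{eq:param} suggests comparing $c(\alpha)$ with
\[
\fS(\alpha)=\sum_\theta q^{h(\theta)}J_{\alpha+\theta}(\Phi^\theta w).
\]
This depends only on $k_1,\dots,k_n$.

\begin{lemm}\label{lemm:virtual}
We have $\fS=\tau+O(q^{-\min_jk_j/5})$. Increasing one $k_j$ by $1$ changes $\fS$ by $O(q^{-k_j/5})$.
\end{lemm}

\begin{proof}
Let $\mathsf Z=\sum_{k_1,\dots,k_n}\fS\cdot\prod_jT_j^{k_j}$. This is $\varrho q^{2-2g}$ times a product of local integrals. By \eqref{eq:defect}, the local integrand is
\[
\Phi_b(y)\,q_b^{3a_b+\sum_j\nu_{j,b}}\prod_jT_j^{|b|\nu_{j,b}},
\]
with $a_b$ and $\nu_{j,b}$ evaluated at $\sigma(y)$. By \eqref{eq:measure} and \eqref{eq:fiber},
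\[
\mathsf Z=\varrho q^{2-2g}\prod_b(1-q_b^{-1})\int_{S(K_b)}\prod_jT_j^{|b|\nu_{j,b}}\,d\tau_b .
\]
Since $\tau_b(\nu_{j,b}=i)\ll q_b^{-i}$, each factor is a Laurent series converging for $0<|T_j|<q$. For $b\notin\Sigma$ the integral equals
\[
\frac{q_b^2+q_b+1-n}{q_b^2}+(1-q_b^{-2})\sum_j\frac{T_j^{|b|}}{q_b-T_j^{|b|}} .
\]
So for $|T_j|\le q^{1/4}$, the Euler factor times $\prod_j(1-T_j^{|b|}/q_b)$ is $1+O(q_b^{-3/2})$.

Comparing with $\prod_jZ_B(T_j/q)$, we see that $\mathsf Z\prod_j(1-T_j)$ is a monomial times a holomorphic function on $|T_j|<q^{1/4}$. Its value at $(1,\dots,1)$ is $\tau$. Its coefficients are $O(q^{-\sum_jk_j/5})$, with all $k_j$ bounded below. The numbers $\fS$ are the partial sums of these coefficients, and both claims follow.
\end{proof}

\subsection{The sieve}

\begin{prop}\label{prop:sieve}
If $\alpha$ satisfies \textup{(I)} or \textup{(II)} and $\lambda$ is large, then
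\[
c(\alpha)=\fS(\alpha)+O(q^{-\delta_1\lambda/120+\epsilon h}).
\]
\end{prop}

\begin{proof}
We use \eqref{eq:param} with $A=S^\circ(K)$. Fix $\theta$, write $\Phi=\Phi^\theta$, and drop the subscript $\alpha+\theta$. Put $z=\lfloor\delta_1\lambda/40\rfloor$ and
\[
w_z(y)=\sum_{Z\subset\Bad(y),\ \deg Z\le z}\mu(Z).
\]

\emph{The truncated sum.} We apply Proposition~\ref{prop:equi} to each of the $O(q^z)$ terms. As $n\le8$, this gives
\[
q^{-h(\alpha+\theta)}I(\Phi w_z)=J(\Phi w_z)+O(q^{-z+\epsilon h}).
\]
The complement of $\cU$ has $O(q_b^{n-2})$ points modulo $b$. So by \eqref{eq:volume}, the indicator function of $Z\subset\Bad(y)$ has $J\ll q^{-(2-\epsilon)\deg Z}$. In particular $\Bad(y)$ is finite almost everywhere. M\"obius inversion gives $J(\Phi w_z)=J(\Phi w)+O(q^{-z/2})$.

\emph{The lines.} Let $\Delta(s)$ be an equation for the image in $\bP^2$ of the union of the lines. The difference $I-I^A$ is the integral over $\Delta(s)=0$. Choose a closed point $b_1$ of degree $2z$. If $\Delta(s)=0$, then modulo $b_1$ either some $y_j$ is infinite or $\Delta(\sigma(y))=0$. This leaves $O(q_{b_1}^{n-1})$ residue classes. Since $w_z\ll q^z$, Proposition~\ref{prop:equi} and \eqref{eq:volume} give
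\[
I(\Phi w_z)-I^A(\Phi w_z)\ll q^{h+z}(q^{-2z}+q^{4nz-40z+\epsilon h})\ll q^{h-z+\epsilon h}.
\]

\emph{The tail.} For a quasi-section in the support of $\Phi$ over $P\in A$, put $e=\sum_{b\notin\Sigma}|b|e_b(y)$. By \eqref{eq:class} and Lemma~\ref{lemm:defect}(1),
\[
h(\bh(P))=h-e,\qquad F_1.\bh(P)\le F_1.\alpha,\qquad \deg\Bad(y)\le e\le h+O(1).
\]
Thus $w-w_z$ vanishes unless $e>z$, and $|w-w_z|\le2^{\#\Bad(y)}\ll q^{\epsilon h}$.

Fix $P$. The places where it reduces into a line $p_ip_j$ have total degree $O(h)$. So Lemma~\ref{lemm:defect}(2) gives
\[
\prod_{b\notin\Sigma}\sum_{i\ge0}V_b(i)q_b^{-2i/3}\ll q^{\epsilon h}\prod_b\bigl(1+O(q_b^{-4/3})\bigr)\ll q^{\epsilon h}.
\]
The places of $\Sigma$ contribute at most $1$, by \eqref{eq:fiber}. Hence the integral of $\Phi$ over the quasi-sections with given $P$ and $e$ is $O(q^{2e/3+\epsilon h})$.

By Lemma~\ref{lemm:upper}, the number of possible $P$ is $O(q^{h-e+\epsilon h})$ in case (I). In case (II) it is $O(q^{\max\{h-e,h/4\}+\epsilon h})$. Summing over $z<e\le h+O(1)$, we find
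\[
I^A(\Phi w)-I^A(\Phi w_z)\ll q^{\epsilon h}(q^{h-z/3}+q^{11h/12})\ll q^{h-z/3+\epsilon h}.
\]
The three steps together prove the proposition.
\end{proof}

\subsection{Adding a conic}

\begin{prop}\label{prop:conic}
Let $\alpha$ be admissible and let $u$ be large. Assume one of the following:
\begin{itemize}
\item[(a)] $x_1\ge|D|+2u$;
\item[(b)] $x_1\ge2u$, $x_2\ge0$ and $\ell(\alpha)\ge u$.
\end{itemize}
Then $c(\alpha+F_1)-c(\alpha)\ll q^{-u/4+\epsilon h}$.
\end{prop}

\begin{proof}
Both terms are $O(q^{\epsilon h})$ by Lemma~\ref{lemm:upper}. So we may assume that $u$ exceeds any fixed multiple of $\epsilon h$. A smooth conic meets the lines in $O(1)$ points, so the same lemma gives
\[
\sN(\alpha)=\sum_C\sN_C(\alpha)+O(q^{h-x_1}),
\]
and likewise for $\alpha+F_1$.

Fix $C$ and apply \eqref{eq:param} with $A=C(K)\setminus E_1$. Write $s=(\gamma,s')$ and $y=(y_1,y')$. Since $v_1=(1,0,0)$, the equation $\sigma(y)=ts$ consists of a condition on $(t,s',y')$ and an equation $y_1=t(\gamma+\xi)$, where $\xi$ depends only on $(t,y')$. So $I^A_{\alpha+\theta}(\Phi^\theta w)$ is the integral, over triples $(t,s',y')$, of
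\begin{equation}\label{eq:inner}
\sum_{\substack{y_1\in t(K+\xi)\\ \kappa(y_1)=k_1(\alpha+\theta)}}\phi(y_1),\qquad\text{where }\phi(y_1)=(\Phi^\theta w)(y_1,y').
\end{equation}
Adding $F_1$ to $\alpha$ increases $k_1$ by one. It changes neither the domain of triples nor $\phi$. We keep only the triples with $\phi\ne0$.

At $b\notin\Sigma$, the function $\phi$ excludes at most two values of $y_1$ in $\bP^1(\cO_b/\varpi_b)$. It excludes none unless, for some $j\ge2$, either $y_j$ has a pole at $b$ or the idele $t\det(v_1,v_j,s)$ has a zero at $b$. This idele has degree $-D+O(1)$, and it is a fixed linear combination of $y_2,\dots,y_n$. So these places have total degree $O(h)$.

It follows that $\phi$ is a linear combination of $O(q^{\epsilon h})$ indicator functions of classes $\omega\in\bP^1(\cO_M)$, with bounded coefficients. Its mean value $\mathfrak m$ on $\prod_b\bP^1(\cO_b)$ satisfies $\mathfrak m\gg q^{-\epsilon h}$, because $1-2/(q_b+1)\ge1/3$.

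Call $C$ \emph{balanced} if $\iota(\cE_\xi)\le x_1-u$ for all its triples and all $\theta$. For such $C$ we use Lemma~\ref{lemm:ranktwo}(2) when $\deg M\le u/4$, and Lemma~\ref{lemm:ranktwo}(1) otherwise. This shows that \eqref{eq:inner} equals
\[
\mathfrak c\,\mathfrak m\,q^{x_1(\alpha+\theta)}\bigl(1+O(q^{-u/4+\epsilon h})\bigr).
\]
The same formula holds for $\alpha+F_1$, where $x_1$ is larger by $2$. Hence
\[
\sN_C(\alpha+F_1)=q^2\sN_C(\alpha)\bigl(1+O(q^{-u/4+\epsilon h})\bigr).
\]
Under (a) every conic is balanced, since $\iota(\cE_\xi)\le|D|+O(1)$, and we are done.

Assume (b), and let $C$ be unbalanced. Then some $\cE_\xi$ has a line subbundle of excess less than $u-x_1$. It is not the subbundle through $(1,0)$, whose excess is $2k_1-x_1+O(1)$. So there is $y_1\in t(K+\xi)$ with
\begin{equation}\label{eq:unbalanced}
2\kappa(y_1)-D<u-x_1+O(1).
\end{equation}
Then $(y_1,y')$ is a quasi-section over a point $P'\in C(K)$. Its class is $\alpha-rF_1+O(1)$, with $r\ge x_1-u/2-O(1)$. By \eqref{eq:class}, Lemma~\ref{lemm:defect}(1) and $x_2\ge0$, both $h(\bh(P'))$ and $2F_2.\bh(P')$ are at most $h-2x_1+u+O(1)$.

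We claim that $P'$ lies on a smooth member of $|F_2|$. Otherwise it lies on a line $L=H-E_2-E_j$ with $j\ge3$. Then $y_1$ is a linear combination of the $y_i$ with $i\notin\{1,2,j\}$, with fixed nonzero coefficients. Since $\phi\ne0$, the polar divisors of these $y_i$ overlap in bounded degree. Therefore
\[
2\kappa(y_1)-D=2\sum_{i\notin\{1,2,j\}}k_i-D+O(1)=2L.\alpha-x_1+O(1).
\]
As $L.\alpha\ge u$, this contradicts \eqref{eq:unbalanced}.

Since $P'$ determines $C$, Lemma~\ref{lemm:upper}(1) shows that there are $O(q^{h-2x_1+u+\epsilon h})$ unbalanced conics. Each contributes $O(q^{x_1+\epsilon h})$ to either count. Their total contribution is $O(q^{h-u+\epsilon h})$.
\end{proof}

\subsection{The main result}

Let $n\le5$, and let $\Lambda$ be the set of admissible integral classes in the chamber. Write $\alpha'\preceq\alpha$ if $m_i(\alpha')\le m_i(\alpha)$ for all $i$.

\begin{theo}\label{theo:main}
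There are an absolute constant $\delta>0$ and a function $c^*$ on $\Lambda$ such that
\[
c^*(\alpha)\ll q^{-\delta h(\alpha)},\qquad c(\alpha)=\sum_{\alpha'\in\Lambda,\ \alpha'\preceq\alpha}c^*(\alpha')\qquad(\alpha\in\Lambda).
\]
\end{theo}

\begin{proof}
Extend $c|_\Lambda$ by zero to a function $\tilde c$ on all integral classes, and put
\[
c^*(\alpha)=\sum_{I\subset\{0,\dots,n\}}(-1)^{\#I}\,\tilde c\Bigl(\alpha-\sum_{i\in I}\beta_i\Bigr).
\]
The identity follows by telescoping.

For the bound we may assume that $h$ is large. If $m_i\ge1$, the nonzero terms pair off into differences $c(\alpha')-c(\alpha'-\beta_i)$. Here both classes lie in $\Lambda$, within a bounded distance of $\alpha$. It suffices to find one $i$ for which these differences are $O(q^{-\delta h})$.

Suppose that $\lambda\ge h/1000$. Since $\sum_ih(\beta_i)\le24$, we can choose $i$ with $m_i\ge h/24$. Subtracting $\beta_i$ lowers $k_1,\dots,k_i$ by one and fixes the other $k_j$. Each of $k_1,\dots,k_i$ is at least $m_i-O(1)$. Proposition~\ref{prop:sieve} and Lemma~\ref{lemm:virtual} give the bound.

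Suppose that $\lambda<h/1000$. We have $\lambda=m_0+m_3+\dots+m_n$. Hence $|D|\le2\lambda+O(1)$ and $h\le2m_1+4m_2+6\lambda+O(1)$. It follows that $k_1\ge h/5$ and $x_1\ge h/3$.

If $m_1\ge1$, we take $i=1$ and apply Proposition~\ref{prop:conic}(a) with $u=h/10$. If $m_1=0$, then $m_2\ge1$ and $x_2=x_1$. We take $i=2$ and apply the same proposition twice, the second time with $p_1$ and $p_2$ interchanged.
\end{proof}

\section{Applications}

\subsection{Split quintic and quartic del Pezzo surfaces}

\begin{proof}[Proof of Theorem~\ref{theo:I}]
Choose a marking whose chamber contains $\alpha$. For every $r\ge0$, Theorem~\ref{theo:main} gives
\[
|c(\alpha-rK_S)-c(\alpha)|\le\sum_{\alpha'\in\Lambda,\ m_n(\alpha')>\ell(\alpha)}|c^*(\alpha')|\ll q^{-\delta\ell(\alpha)}.
\]
As $r\to\infty$, the invariants $\lambda$, $k_j$ and $h$ of $\alpha-rK_S$ all grow linearly. So $c(\alpha-rK_S)\to\tau$, by Proposition~\ref{prop:sieve} and Lemma~\ref{lemm:virtual}.
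\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:II}]
The relatively open faces of the chambers partition the set of classes. For a suitable marking, the admissible classes in a face form the subset of $\Lambda$ on which each of $m_0,\dots,m_{n-1}$ is prescribed to be zero or to be positive.

Fix $\alpha'\in\Lambda$, and sum $T^{h(\alpha)}$ over the classes $\alpha\succeq\alpha'$ in this subset. The result is either zero or of the form
\[
T^{h(\alpha')+O(1)}\prod_{i\in I}(1-T^{h(\beta_i)})^{-1},\qquad I\subset\{0,\dots,n\}.
\]
Every $h(\beta_i)$ divides $60$. So by Theorem~\ref{theo:main}, the Laurent series
\[
(1-T^{60})^{n+1}\sum_dq^{-d}\sN_dT^d
\]
converges for $0<|T|<q^\delta$. By Cauchy's formula, $q^{-d}\sN_d=\mathsf P(d)+O(q^{-\delta d/2})$, where $\mathsf P$ is a quasi-polynomial of period dividing $60$.

Theorem~\ref{theo:main} also shows that $c$ is bounded. For each $i$, there are $O(d^{n-1})$ admissible classes with $h=d$ and $\ell=i$. Theorem~\ref{theo:I} therefore gives $q^{-d}\sN_d=\alpha(S)\tau d^n+O(d^{n-1})$. This identifies the leading term of $\mathsf P$.
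\end{proof}

\subsection{Lower bounds for low degree del Pezzo surfaces}

\begin{proof}[Proof of Theorem~\ref{theo:III}]
Choose a marking with $F=F_1$ and $F'=F_2$, so that $\mathfrak I=\min\{x_1,x_2\}$. Put $u=\frac12\min\{\mathfrak I(\alpha),\ell(\alpha)\}$. By Lemma~\ref{lemm:upper} we may assume that $u$ is large.

Adding $F_1$ or $F_2$ to a class fixes $D$ and $\lambda$. It does not decrease $x_1$, $x_2$ or $\ell$. Put
\[
r_2=2(|D|+\lambda),\qquad r_1=r_2+4F_1.(\alpha+r_2F_2).
\]
Both numbers are $O(h)$, and $\alpha^*=\alpha+r_1F_1+r_2F_2$ satisfies (II). Applying Proposition~\ref{prop:conic}(b) at each of the $r_1+r_2$ steps gives
\[
c(\alpha)=c(\alpha^*)+O(q^{-u/4+\epsilon h}).
\]
The invariants $\lambda$ and $k_j$ of $\alpha^*$ are at least $2u$. So Proposition~\ref{prop:sieve} and Lemma~\ref{lemm:virtual} prove the first assertion.

On a chamber we have
\[
x_1\ge x_2=m_0+2m_2+\sum_{i\ge3}(5-i)m_i .
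\]
For any $\eta>0$, we obtain $c(\alpha)\to\tau$ uniformly as $h\to\infty$ on the part of the chamber where $\min\{x_2,m_n\}\ge\eta h$. Let $\eta\to0$. The lower limit is then at least the proportion of the simplex $\{m_i\ge0,\ h=1\}$ on which $x_2>0$.

To compute this proportion, let $\mathsf e_i=h(\beta_i)m_i$ be independent standard exponential variables. Then $x_2=U-V$, where
\[
U=\tfrac13\mathsf e_0+\tfrac12\mathsf e_2+\tfrac13\mathsf e_3+\tfrac15\mathsf e_4
\]
and $V$ is the sum of the first $n-5$ terms of $\frac13\mathsf e_6+\mathsf e_7+3\mathsf e_8$. For $n=6,7,8$, the probability that $V>v$ is respectively
\[
e^{-3v},\qquad \tfrac32e^{-v}-\tfrac12e^{-3v},\qquad \tfrac{27}{16}e^{-v/3}-\tfrac34e^{-v}+\tfrac1{16}e^{-3v}.
\]
The expectations of $e^{-3U}$, $e^{-U}$ and $e^{-U/3}$ are $\frac1{16}$, $\frac5{16}$ and $\frac{729}{1120}$. So the probability that $V>U$ is respectively $\frac1{16}$, $\frac7{16}$ and $\frac{15553}{17920}$. This proves the second assertion.
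\end{proof}

\begin{rema}\label{rema:cubic}
On a quartic surface, the class $-mK_S$ has $x_j=0$ for all $j$. The functions $f_j$ are then bounded, and Proposition~\ref{prop:mixing} applies. On a cubic surface the same class has $x_j=-m$. All six functions $f_j$ are then supported on sets of measure $O(q^{-m})$, and the saving in Proposition~\ref{prop:mixing} is far too small to compensate. We leave this case open.
\end{rema}

\begin{thebibliography}{DLTT25}

\bibitem[BFG26]{BFG26} C.~Bernert, L.~Faisant and J.~Glas, \emph{Motivic counting of curves on split quintic del Pezzo surfaces}, arXiv:2603.27668.

\bibitem[BM23]{BM23} V.~Blomer and P.~Michel, \emph{The unipotent mixing conjecture}, J. Anal. Math. 151 (2023), 25--57.

\bibitem[Bou03]{Bou03} D.~Bourqui, \emph{Fonction z\^eta des hauteurs des vari\'et\'es toriques d\'eploy\'ees dans le cas fonctionnel}, J. Reine Angew. Math. 562 (2003), 171--199.

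\bibitem[CHH88]{CHH88} M.~Cowling, U.~Haagerup and R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988), 97--110.

\bibitem[DLTT25]{DLTT25} R.~Das, B.~Lehmann, S.~Tanimoto and P.~Tosteson, \emph{Homological stability and Manin's conjecture for rational curves on quartic del Pezzo surfaces}, with an appendix by W.~Sawin and M.~Shusterman, arXiv:2506.17071.

\bibitem[Dri88]{Dri88} V.~G.~Drinfeld, \emph{The proof of Petersson's conjecture for $\GL(2)$ over a global field of characteristic $p$}, Funct. Anal. Appl. 22 (1988), 28--43.

\bibitem[FMT89]{FMT} J.~Franke, Yu.~I.~Manin and Yu.~Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. 95 (1989), 421--435.

\bibitem[Fur77]{Fur77} H.~Furstenberg, \emph{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Anal. Math. 31 (1977), 204--256.

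\bibitem[GH24]{GH24} J.~Glas and L.~Hochfilzer, \emph{Rational points on del Pezzo surfaces of low degree}, preprint, 2024.

\bibitem[Gla25]{Glas25} J.~Glas, \emph{Linear growth and moduli spaces of rational curves}, arXiv:2505.07645.

\bibitem[HB97]{HB97} D.~R.~Heath-Brown, \emph{The density of rational points on cubic surfaces}, Acta Arith. 79 (1997), 17--30.

\bibitem[MW95]{MW95} C.~M\oe glin and J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.

\bibitem[Muk04]{Mukai} S.~Mukai, \emph{Geometric realization of $T$-shaped root systems and counterexamples to Hilbert's fourteenth problem}, in Algebraic transformation groups and algebraic varieties, Springer, 2004, 123--129.

\bibitem[Nag59]{Nagata} M.~Nagata, \emph{On the 14-th problem of Hilbert}, Amer. J. Math. 81 (1959), 766--772.

\bibitem[Pey95]{Peyre} E.~Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. 79 (1995), 101--218.

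\bibitem[Pey21]{Peyre21} E.~Peyre, \emph{Beyond heights: slopes and distribution of rational points}, in Arakelov geometry and Diophantine applications, Lecture Notes in Math. 2276, Springer, 2021.

\bibitem[Tan25]{Tan25} S.~Tanimoto, \emph{The spaces of rational curves on del Pezzo surfaces via conic bundles}, arXiv:2506.18239.

\bibitem[Tan26a]{Tan26a} S.~Tanimoto, \emph{On Manin's conjecture for quartic del Pezzo fibrations}, arXiv:2608.28471.

\bibitem[Tan26b]{Tan26b} S.~Tanimoto, \emph{On the linear growth conjecture for del Pezzo fibrations}, arXiv:2612.11080.

\bibitem[Ven10]{Ven10} A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010), 989--1094.

\end{thebibliography}

\end{document}
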